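\documentclass[draftcls,onecolumn,11pt]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\tu}{\tilde{\mathbf{u}}}
\newcommand{\tv}{\tilde{\mathbf{v}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Polynomial-Time Interpolation of Supersparse Rational Functions and Blind Identification of Multipath Channels}
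\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Recovering a rational function from its values is a basic task in system identification and in symbolic computation. This paper concerns supersparse rational functions, whose numerator and denominator have few terms but may have exponentially large degree. Known interpolation algorithms take time that is either polynomial in the degree or exponential in the number of terms. It is shown that a multivariate rational function with integer coefficients can be recovered, from approximate values at random points of the unit torus, in time polynomial in the number of variables, the number of terms of its reduced form, the bit length of the coefficients, and the logarithm of the degree. The points are chosen nonadaptively, and nothing is assumed about the separation of exponents, zeros or poles. The algorithm transfers a principle from the identification of underspread linear systems: delays can be located before the gains attached to them are known, provided that these gains vary slowly. Finally, the result is applied to blind identification of two coprime sparse multipath channels, at a cost that is polylogarithmic in the delay spread.
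\end{abstract}

\begin{IEEEkeywords}
Blind deconvolution, lacunary polynomials, Mahler measure, rational interpolation, sparse interpolation, system identification
\end{IEEEkeywords}

\section{Introduction}
Many objects in engineering and computer algebra are rational functions that can be evaluated long before they can be written down. The frequency response of a feedback network is one example. Others are the ratio of the spectra recorded by two sensors \cite{xltk} and an entry of the solution of a linear system with polynomial coefficients. In each case one would like to pass from values to a formula at a cost comparable with the length of that formula.

Mathematically, the unknown is a fraction in lowest terms,
\begin{align}\label{eq:f}
f(X_1,\dots,X_n)=\frac{P(X)}{Q(X)}=\frac{\sum_a p_aX^a}{\sum_a q_aX^a},
\end{align}
involving at most $K$ monomials, with degree at most $D$ in each variable and integer coefficients of modulus at most $2^h$. Such a fraction is described by $O(K(h+n\log D))$ bits. When size is measured in this way, so that $D$ may be exponentially large, $f$ is called \emph{supersparse} or \emph{lacunary}. We ask whether $f$ can be interpolated in time polynomial in $n$, $K$, $h$ and $\log D$.

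For polynomials ($Q=1$) the answer has long been known. Methods descending from those of Prony and of Ben-Or and Tiwari \cite{bt}, as well as Fourier methods, run in polynomial time under several kinds of access; see the survey \cite{roche}. One standard kind, and the one used here, is approximate evaluation on the unit circle or torus \cite{mansour,gll,gr}.

For rational functions the literature falls into two groups. The methods of \cite{kt,ky,cl,vdhl} separate $P$ from $Q$ by dense univariate interpolation, and their cost is polynomial in $D$. Grigoriev, Karpinski and Singer \cite{gks} and Kaltofen and Nehring \cite{kn} avoid this dependence on $D$, but their cost is exponential in $K$. To the best of our knowledge, it has remained open since \cite{gks} whether both exponential costs can be avoided at once, even for $n=1$.

In this paper we show that they can, for the reduced fraction \eqref{eq:f} and approximate evaluation on the torus. The algorithm is randomized, and its guarantee holds for every input.

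Our starting point is the work of Bajwa, Gedalyahu and Eldar \cite{bge} on underspread linear systems, which builds on \cite{ge}. They absorb the Doppler-shifts of a system into slowly varying gains, one for each delay. The delays are then estimated with these gains left arbitrary, and the gains are analyzed afterwards. We view the exponents in \eqref{eq:f} in the same way. Once they are known to within $\Delta$, their coarse positions act as delays, and their unknown offsets act as Doppler-shifts that produce slowly varying gains. The new difficulty is that values of $f$ determine $(P,Q)$ only up to a common multiplier, which can oscillate as fast as $Q$ itself. Our main technical result, Theorem~\ref{thm:rigid}, shows that a linear program of polynomial size forces this multiplier to vary slowly too. The exponents can then be located to within $\Delta/2$ without knowing the multiplier, and the process repeats.

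Several other ingredients are classical. The linear equation that we solve is the usual linearization of rational interpolation, called the cross-relation in blind identification \cite{xltk}. Finding exponents one bit at a time is familiar from sparse Fourier algorithms \cite{mansour}. The proof of Theorem~\ref{thm:rigid} uses a $\bar\partial$-correction of the kind used for the corona problem \cite{hormander}, followed by a local form of the argument behind Krein's theorem on entire functions of bounded type in two half-planes \cite{levin}.

Section~\ref{sec:prob} states the model and the main theorem. Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:suff} proves it correct. Section~\ref{sec:disc} compares the result with earlier work and lists its limitations. Section~\ref{sec:app} treats blind identification.

We use the following notation. Vectors and matrices of polynomials or of their values are set in bold. Logarithms are to base $2$, $\log^+y=\max(\log y,0)$, and $\TT$ is the unit circle. The Euclidean norm is $\|\cdot\|$, and $\langle\mbf a,\mbf b\rangle=\sum_j a_j\overline{b_j}$. For a Laurent polynomial, or a vector of them, $\|\cdot\|_1$ is the sum of the moduli of all coefficients. For pairs we write $\mbf a\wedge\mbf b=a_1b_2-a_2b_1$, so that
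\begin{align}\label{eq:plucker}
(\mbf a\wedge\mbf b)\,\br=(\mbf a\wedge\br)\,\mbf b-(\mbf b\wedge\br)\,\mbf a .
\end{align}

\section{Problem Formulation and Main Results}\label{sec:prob}
Write $\bh=(P,Q)=\sum_a\bh_aX^a$, where the sum is over the exponent vectors with $\bh_a=(p_a,q_a)\neq0$. We make three assumptions.
\begin{enumerate}
\item[\textbf{[A1]}] The sum has at most $K$ terms, each $a$ lies in $\{0,\dots,D\}^n$, and $p_a,q_a$ are integers of modulus at most $2^h$. The positive integers $K$, $D$ and $h$ are given.
\item[\textbf{[A2]}] $P$ and $Q$ have no common factor in $\ZZ[X_1,\dots,X_n]$ other than $\pm1$.
\item[\textbf{[A3]}] Given an integer $b$ and a point $\zeta\in\TT^n$ whose angles are dyadic multiples of $2\pi$, a black box returns a pair $\br$ of complex dyadic numbers with
\begin{align}\label{eq:oracle}
1/2\le\|\br\|\le2,\qquad |\br\wedge\bh(\zeta)|\le2^{-b}.
\end{align}
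\end{enumerate}

Let $\ell$ be the least power of two with $\ell\ge\max\{\ell_0,K,h,n\log(2D+1)\}$. All constants in $O(\cdot)$ are absolute, and $\ell_0$ is an absolute constant large enough for the comparisons of growth rates made below. For instance, $\|\bh\|_1\le2\ell2^\ell\le2^{2\ell}$.

\begin{remark}
Assumption \textbf{[A3]} asks only for an approximate value of $f$. If $\hat f$ is within $2^{-b-2\ell-1}$ of $f(\zeta)$, then $(\hat f,1)$, rescaled by a power of two, satisfies \eqref{eq:oracle}. Near a pole one may approximate $1/f$ instead. The errors and the scaling of $\br$ may be adversarial, and only $O(b+\ell)$ bits of $\br$ need be read. Exact values at typical rational points have exponentially many bits, so a polynomial-time algorithm could not read them in full.
\end{remark}

\begin{theorem}[Interpolation of Supersparse Rational Functions]\label{thm:main}
Under \textbf{[A1]}--\textbf{[A3]}, there is a randomized algorithm that outputs $\pm(P,Q)$ with probability at least $9/10$. The number of queries, the accuracy $b$, and the number of bit operations are all bounded by a polynomial in $n$, $K$, $h$ and $\log D$. The queries do not depend on the answers.
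\end{theorem}

Since the correct output is unique up to sign, repetition and a majority vote make the failure probability exponentially small. The proof of Theorem~\ref{thm:main} has two parts:
\begin{enumerate}
\item[\textbf{[1]}] a procedure that halves the uncertainty in the exponents in each round and then computes the coefficients (Section~\ref{sec:alg});
\item[\textbf{[2]}] conditions on the random choices that guarantee its success, together with a proof that they are likely to hold (Section~\ref{sec:suff}).
\end{enumerate}

\section{Polynomial-Time Interpolation of Rational Functions}\label{sec:alg}
The procedure consists of a sampling stage and a recovery stage. Both work with a single variable $x$, which we introduce first. Put $w=(1,2D+1,\dots,(2D+1)^{n-1})$, and let $a_0$ minimize $w\cdot a$ over the exponent vectors of $\bh$. With new indeterminates $Z=(Z_1,\dots,Z_n)$, define
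\begin{align}\label{eq:v}
\bv(Z,x)=x^{-w\cdot a_0}\,\bh(Z_1x^{w_1},\dots,Z_nx^{w_n})=\sum_{e\in\cE}\bv_ex^e .
\end{align}
The numbers $e=w\cdot(a-a_0)$ are distinct, so $\bv_e=\bh_aZ^a$. We have $|\cE|\le\ell$, $\min\cE=0$ and $E:=\max\cE<2^\ell$.

The two entries of $\bv$ are coprime in $\QQ(Z)[x]$. Indeed, $P$ and $Q$ remain coprime in the Laurent ring $\QQ[X^{\pm1},x^{\pm1}]$, which the substitution $X_j\mapsto Z_jx^{w_j}$ maps isomorphically onto $\QQ[Z^{\pm1},x^{\pm1}]$. By Gauss's lemma the only possible common factor in $\QQ(Z)[x]$ is a power of $x$, and $\bv_0\ne0$ rules this out.

There is one round for each resolution $\Delta=2^\ell,2^{\ell-1},\dots,\ell^{27}$. The parameters, which we have not tried to optimize, are
\begin{gather}
k=\ell^{18},\quad B=2^{2\ell^5},\quad N=\ell^{30},\quad M=\ell^2N^6,\quad b=2\ell^{31},\\
\eta=\Delta/\ell^{27},\quad s=\Delta/(8\ell),\quad T=\ell^3/s,\quad \rho=\ell^8/\Delta,\quad d=\ell^5\Delta .
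\end{gather}
Note that $\eta$ and $s$ are positive integers, that $2^{-\ell}\le\rho\le\ell^{-19}$, and that $d\rho=\ell^{13}$.

\subsection{The Sampling Stage}
For each round, independently draw $z$ uniformly from $\TT^n$, $\omega$ uniformly from $\TT$, and $\theta_1,\dots,\theta_M$ uniformly from $[-1/\eta,1/\eta]$. Within that round, every polynomial in $(Z,x)$ is also regarded as a function of a complex variable $\theta$ through
\begin{align}\label{eq:spec}
Z=z,\qquad x=\omega\exp(\ii\theta).
\end{align}
Exponents of $x$ thus become frequencies in $\theta$. By \eqref{eq:v}, the black box provides pairs $\br_t$ with
\begin{align}\label{eq:data}
1/2\le\|\br_t\|\le2,\qquad|\br_t\wedge\bv(\theta_t)|\le2^{-b},\qquad t=1,\dots,M.
\end{align}
For the last step we also draw $M$ independent uniform points $\zeta_t\in\TT^n$ and obtain answers $\br'_t$ satisfying \eqref{eq:oracle}.

These random variables are continuous, but only polynomially many of their leading bits are ever generated. Since $\bh$ is $2^{O(\ell)}$-Lipschitz on the torus, an answer of accuracy $b+1$ at a sufficiently close dyadic point is an answer of accuracy $b$ at the ideal point. The analysis refers to the ideal points throughout.

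\subsection{The Recovery Stage}
\subsubsection{Recovery of the Exponents}
Call a set $\Xi\subset\ZZ$ a \emph{$\Delta$-estimate} if $|\Xi|\le3\ell$, every element of $\cE$ is within $\Delta$ of $\Xi$, and every element of $\Xi$ is within $\Delta$ of $\cE$. We begin with the $2^\ell$-estimate $\{0\}$. Each round, summarized in Table~\ref{tab:round}, turns a $\Delta$-estimate into a $\Delta/2$-estimate.

The round first looks for a pair $\bu(\theta)=\sum_m\mbf c_m\exp(\ii m\theta)$, with $\mbf c_m\in\CC^2$, such that
\begin{align}\label{eq:lp}
\text{one entry of }\bu(0)\text{ equals }1,\qquad\|\bu\|_1\le B,\qquad|\bu(\theta_t)\wedge\br_t|\le2^{-k}\quad(1\le t\le M).
\end{align}
To solve \eqref{eq:lp}, we replace each modulus by $|\mathrm{Re}|+|\mathrm{Im}|$ and each exponential by a dyadic approximation within $2^{-b}$. For each choice of the normalized entry this gives a rational linear program, solvable in polynomial time \cite{schrijver}. A solution of the program satisfies \eqref{eq:lp} with $2^{1-k}$ in place of $2^{-k}$. Conversely, the program is feasible if \eqref{eq:lp} can be met with the bounds $B/2$ and $2^{-k-2}$.

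The round then passes $\bu$ through a bank of band-pass filters. For real $\alpha<\beta$, let
\begin{align}\label{eq:filter}
\mbf I(\alpha,\beta)=\sum_m\mbf c_m\,\frac{T}{\sqrt{2\pi}}\int_\alpha^\beta\exp\!\big(-T^2(m-\xi)^2/2\big)\,d\xi .
\end{align}
This is a sum of polynomially many values of the error function, so it can be computed to polynomially many bits in polynomial time.

\begin{table}
\caption{One Round of Exponent Recovery}\label{tab:round}
\hrule\smallskip
\begin{enumerate}
\item[(i)] Let $\cF$ be the set of nonnegative multiples of $\eta$ within $2\Delta$ of $\Xi$.
\item[(ii)] Find the least $\mu\in\cF$ for which the program \eqref{eq:lp} is feasible with frequencies in $\cF\cap[0,\mu]$. Let $\bu$ be any solution for this $\mu$.
\item[(iii)] For every multiple $\alpha$ of $s$ within $2\Delta$ of $\Xi$, compute $\|\mbf I(\alpha,\alpha+s)\|$ to within $1/(2B)$.
\item[(iv)] Replace $\Xi$ by the set of those $\alpha$ for which the computed value is at least $1/B$.
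\item[(v)] Abort if no $\mu$ was found or if $|\Xi|>3\ell$.
\end{enumerate}
\smallskip\hrule
\end{table}

\subsubsection{Recovery of the Coefficients}\label{ssec:final}
After the last round, let $\cF'$ consist of the integers $m$ with $0\le m\le((2D+1)^n-1)/2$ that lie within $\ell^{27}/2$ of $\Xi$. Then $|\cF'|\le\ell^{29}$. Each such $m$ equals $w\cdot a(m)$ for a unique $a(m)\in\{-D,\dots,D\}^n$, its balanced expansion in base $2D+1$. We find the least $\mu\in\cF'$ for which there is a Laurent pair $\bu(X)=\sum_{m\in\cF',\,m\le\mu}\mbf c_mX^{a(m)}$ with real coefficients such that
\begin{align}\label{eq:lp2}
\text{one entry of }\mbf c_0\text{ equals }1,\qquad\|\bu\|_1\le2^{3\ell},\qquad|\bu(\zeta_t)\wedge\br'_t|\le2^{-b/2}\quad(1\le t\le M).
\end{align}
This is converted to a linear program as before. Using continued fractions, we round each coefficient of a solution to the nearest fraction with denominator at most $2^\ell$. Finally we multiply by a rational number and a monomial to obtain a pair of integer polynomials with no common integer or monomial factor. This pair is the output. If \eqref{eq:lp2} is infeasible for every $\mu$, we abort.

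\section{Sufficient Conditions for Interpolation}\label{sec:suff}
Until Section~\ref{ssec:end} we consider a single round, and we assume that it starts from a $\Delta$-estimate.

\subsection{Conditions on the Random Choices}\label{ssec:cond}
We need some algebraic objects that depend only on $\bv$ and $\Delta$. The algorithm never computes them.

Split the sumset $\cE+\cE$ into \emph{groups} by cutting at every gap larger than $8\Delta$. For a vector $\mbf y=(\mbf y_e)_{e\in\cE}$ of pairs, define a linear map $\cA$ and a matrix $\mbf M$, with one row for each group $\Gamma$, by
\begin{align}
\cA\mbf y=\sum_{e\in\cE}x^e\mbf y_e,\qquad(\mbf M\mbf y)_\Gamma=\sum_{e+e'\in\Gamma}x^{e+e'-\min\Gamma}\;\mbf y_e\wedge\bv_{e'} .
\end{align}
Then
\begin{align}\label{eq:rows}
(\cA\mbf y)\wedge\bv=\sum_\Gamma x^{\min\Gamma}(\mbf M\mbf y)_\Gamma .
\end{align}
The matrix $\mbf M$ is nonzero and has at most $2\ell$ columns. Its entries lie in $\ZZ[Z,x]$, with degree at most $8\ell^2\Delta$ in $x$ and $\|\cdot\|_1$ at most $2^{2\ell}$. Choose a nonsingular square submatrix of largest size and call its determinant $\delta$. Let $\mbf N$ be the adjugate of this submatrix, padded with zeros to the shape of $\mbf M^T$. The Schur complement of the submatrix vanishes, and so
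\begin{align}\label{eq:ginv}
\mbf M\mbf N\mbf M=\delta\,\mbf M .
\end{align}
The polynomial $\delta$ and the entries of $\mbf N$ and $\mbf N\mbf M$ have degree at most $16\ell^3\Delta$ in $x$ and $\|\cdot\|_1$ at most $2^{O(\ell^2)}$.

Next, split $\cE$ into \emph{clusters} by cutting at every gap larger than $17\ell^3\Delta$. Let $\tv$ be the vector obtained by stacking the pairs $\sum_{e\in C}\bv_ex^{e-\min C}$ over all clusters $C$. Its entries have degree at most $17\ell^4\Delta\le d$. Let $\Phi_0$ be an entry belonging to the lowest cluster that has a nonzero constant term. For the highest cluster $C$, take an entry in which $x^{E-\min C}$ occurs and divide it by this power. The result is a polynomial $\Phi_\infty$ in $1/x$. The constant terms of $\Phi_0$ and $\Phi_\infty$ are nonzero integers times monomials in $Z$, so they have modulus at least $1$ on $\TT^n$.

A round will be shown to succeed under the following conditions.

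\begin{condition}\label{c:runs}
Every nonempty set $J$ of consecutive elements of $\cE$ satisfies $\|\sum_{e\in J}\bv_e(z)\omega^e\|\ge2^{-\ell^5}$.
\end{condition}

\begin{condition}\label{c:means}
The mean of $\log^+(1/|\delta|)$ over the circle $|\theta|=4\rho$ is at most $\ell^{15}$. The mean of $\log^+(1/|\Phi|)$ over the circle $|\theta|=\rho$ is at most $\ell^3$, where $\Phi=\Phi_0$ for $\mathrm{Im}\,\theta\ge0$ and $\Phi=\Phi_\infty$ otherwise.
\end{condition}

\begin{condition}\label{c:coprime}
$\|\tv(\theta)\|\ge2^{-3\ell^{17}}$ for all complex $\theta$ with $|\theta|\le2\rho$.
\end{condition}

\begin{condition}\label{c:norming}
Every trigonometric polynomial $F$ with frequencies in $\cE+\big(\eta\ZZ\cap(\cE+[-3\Delta,3\Delta])\big)$ satisfies $|F(\theta)|\le2^\ell\max_t|F(\theta_t)|$ for all $\theta\in[-1/\eta,1/\eta]$.
\end{condition}

Two standard lemmas are used to estimate their probability.

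\begin{lemma}\label{lem:mahler}
(a) If $A$ is a nonzero polynomial with integer coefficients and $z$ is uniform on the torus, then $\EE\log|A(z)|\ge0$. (b) If a random variable $Y$ satisfies $\EE\log|Y|\ge-\lambda$ and $|Y|\le2^{\lambda'}$, where $\lambda,\lambda'\ge0$, then $\EE\log^+(1/|Y|)\le\lambda+\lambda'$.
\end{lemma}
\begin{proof}
By Jensen's formula, the mean of $\log|A|$ in one variable is at least the logarithm of the modulus of the lowest nonzero coefficient. Induction on the number of variables gives (a). Part (b) follows from $\log^+(1/|Y|)=\log^+|Y|-\log|Y|$.
\end{proof}

\begin{lemma}\label{lem:embed}
Consider a linear space of dimension at most $N$ of functions on a probability space, in which $\sup|F|^2\le\kappa\,\EE|F|^2$ for all $F$. For $M$ independent sample points $p_t$, with probability at least $1-4\kappa N/M$, every $F$ in the space satisfies $\sup|F|^2\le2\kappa\max_t|F(p_t)|^2$.
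\end{lemma}
\begin{proof}
Let $\phi$ be the column vector formed by an orthonormal basis. The hypothesis gives $\|\phi\|^2\le\kappa$ everywhere. The expected squared Frobenius distance of $M^{-1}\sum_t\phi(p_t)\phi(p_t)^H$ from the identity is at most $\EE\|\phi\|^4/M\le\kappa N/M$. With the stated probability this distance is at most $1/2$, and then $\EE|F|^2\le2M^{-1}\sum_t|F(p_t)|^2$ for all $F$.
\end{proof}

We also use the following consequence of \cite[Lemma~5.1]{ckps}. If $F$ is a linear combination of at most $N$ exponentials $\exp(\ii\lambda\theta)$ with arbitrary real frequencies $\lambda$, then on every interval $J$,
\begin{align}\label{eq:ckps}
\sup_J|F|^2\le O(N^5)\,\frac1{|J|}\int_J|F|^2 .
\end{align}

\begin{proposition}\label{prop:prob}
Conditions~\ref{c:runs}--\ref{c:norming} all hold with probability $1-O(\ell^{-2})$.
\end{proposition}
\begin{proof}
\emph{Condition~\ref{c:runs}.} There are at most $\ell^2$ sets $J$. For each of them, some entry of the sum is a nonzero integer polynomial in $(z,\omega)$ bounded by $2^{2\ell}$. By Lemma~\ref{lem:mahler} and Markov's inequality, its modulus is below $2^{-\ell^5}$ with probability at most $2\ell^{-4}$.

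\emph{Condition~\ref{c:means}.} Fix $\theta$ with $|\theta|=4\rho$. Then $|\delta|\le2^{O(\ell^2)}\exp(4d\rho)=2^{O(\ell^{13})}$. Let $\delta_m(Z)x^m$ be the lowest nonzero term of $\delta$ in $x$. Jensen's formula in $\omega$, followed by Lemma~\ref{lem:mahler}(a) for $\delta_m$, gives $\EE\log|\delta|\ge m\log|x|\ge-O(\ell^{13})$. Hence $\EE\log^+(1/|\delta|)=O(\ell^{13})$.

Now fix $\theta$ with $|\theta|=\rho$. We have $|x|\le1$ when $\mathrm{Im}\,\theta\ge0$ and $|1/x|\le1$ otherwise, so $|\Phi|\le2^{2\ell}$. Jensen's formula gives $\EE\log|\Phi|\ge0$, and hence $\EE\log^+(1/|\Phi|)\le2\ell$. Averaging over the two circles and applying Markov's inequality bounds the probability of failure by $O(\ell^{-2})$.

\emph{Condition~\ref{c:coprime}.} If $\Phi_0$ does not depend on $x$, then $|\Phi_0|\ge1$ and we are done. Otherwise, observe that the entries of $\tv$ have no common root in the algebraic closure of $\QQ(Z)$, since such a root would be a common root of the entries of $\bv$. The product of $\sum_j\lambda_j\tilde v_j(\xi)$ over the roots $\xi$ of $\Phi_0$ is therefore a nonzero polynomial of degree at most $d$ in the $\lambda_j$. It is nonzero for some integers $\lambda_j\in[0,d]$. For these, $\Psi=\sum_j\lambda_j\tilde v_j$ has $\|\Psi\|_1\le2^{4\ell}$, and the resultant $R(Z)$ of $\Phi_0$ and $\Psi$ with respect to $x$ is a nonzero integer polynomial.

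Given $z$, call a root $\xi$ of $\Phi_0(z,\cdot)$ \emph{bad} if $|\Psi(z,\xi)|<2^{-\ell^{16}}$, and let $\nu(z)$ be the number of bad roots. Let $c$ be the leading coefficient of $\Phi_0(z,\cdot)$ and let $m=\deg_x\Psi\le d$. Then $R(z)=c^m\prod_\xi\Psi(z,\xi)$. We have $|\Psi(z,\xi)|\le2^{4\ell}\max(1,|\xi|)^m$, and Jensen's formula gives $|c|\prod_\xi\max(1,|\xi|)\le2^{2\ell}$. Thus
\begin{align}
\log|R(z)|\le6\ell d-\ell^{16}\nu(z),
\end{align}
and Lemma~\ref{lem:mahler}(a) yields $\EE\,\nu\le6d/\ell^{15}$. Over the choice of $\omega$, a given root lies in $\Omega=\{\omega\exp(\ii\theta):|\theta|\le3\rho\}$ with probability at most $\rho$. So $\Omega$ contains no bad root, except with probability $6d\rho/\ell^{15}=6\ell^{-2}$.

Assume that $\Omega$ contains no bad root, let $|\theta|\le2\rho$, and put $\epsilon=2^{-2\ell^{16}}$. The disk of radius $\epsilon$ about $x$ lies in $\Omega$, where $|\partial\Psi/\partial x|\le2^{O(\ell^{13})}$. If this disk contains a root of $\Phi_0$, then $|\Psi(x)|\ge2^{-\ell^{16}-1}$, and $\|\tv\|\ge|\Psi(x)|/(2\ell d)$ is large enough.

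If it contains no root, then factoring $\Phi_0$ shows that its derivatives in $x$ satisfy $|\Phi_0^{(j)}(x)|/j!\le(d/\epsilon)^j|\Phi_0(x)|$. Let $q(y)=\prod_m(1-y/m)$, the product being over the fewer than $\ell$ positive exponents of $\Phi_0$. Write $q(y)=\sum_{j<\ell}q_j\binom yj$. The $q_j$ are finite differences of $q$ at $0$, so $|q_j|\le(2\ell)^\ell$. Since $q(0)=1$ and $q$ vanishes at the other exponents, the constant term of $\Phi_0$ equals $\sum_{j<\ell}q_jx^j\Phi_0^{(j)}(x)/j!$. Using $|x|\le2$, we get
\begin{align}
1\le\ell\,(2\ell)^\ell\,(2d/\epsilon)^\ell\,|\Phi_0(x)|\le2^{3\ell^{17}}|\Phi_0(x)| .
\end{align}

\emph{Condition~\ref{c:norming}.} There are at most $\ell^2(6\ell^{27}+1)\le N$ frequencies. By \eqref{eq:ckps}, Lemma~\ref{lem:embed} applies with $\kappa=O(N^5)$. The failure probability is $O(\ell^{-2})$, and $\sqrt{2\kappa}\le2^\ell$.
\end{proof}

\subsection{Solutions of the Linear Program}
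The program \eqref{eq:lp} constrains $\bu\wedge\bv$ only on a short interval. To obtain a statement about coefficients we multiply by the pulse
\begin{align}
W(\theta)=\Big(\frac1{8\eta}\sum_{j=0}^{8\eta-1}\exp(\ii j\theta)\Big)^k .
\end{align}
Its coefficients are nonnegative and sum to $1$, and its frequencies lie in $[0,8k\eta]$. For real $\theta$ with $1/\eta\le|\theta|\le\pi$ we have $|W|\le(\pi/8)^k\le2^{-k}$. For complex $\theta$ with $|\theta|\le\rho$ we have
\begin{align}\label{eq:W}
|W(\theta)-1|\le\exp(8k\eta\rho)-1=\exp(8/\ell)-1\le1/2 .
\end{align}

\begin{proposition}\label{prop:lp}
Under Conditions~\ref{c:runs} and \ref{c:norming}, step (ii) of Table~\ref{tab:round} finds a solution $\bu$. The frequencies of $W\bu$ lie in
\begin{align}\label{eq:support}
\big(\cE+[-4\Delta,4\Delta]\big)\cap[0,E+1/\rho],
\end{align}
and we have $\|W\bu\|_1\le B$ and $\|W\bu\wedge\bv\|_1\le2^{-k/2}$.
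\end{proposition}
\begin{proof}
Let $L_{-k},\dots,L_k$ be the Lagrange polynomials for the nodes $-k,\dots,k$. For real $|y|\le1/2$ we have $|\prod_j(y-j)|\le|y|(k!)^2$. Since $(k+j)!(k-j)!\ge(k!)^2$ and $|y-j|\ge|y|$, it follows that $|L_j(y)|\le1$. The interpolation error formula, applied to real and imaginary parts, gives
\begin{align}\label{eq:lagrange}
\Big|\exp(\ii y\varphi)-\sum_jL_j(y)\exp(\ii j\varphi)\Big|\le\frac{(k!)^2}{(2k+1)!}\le4^{-k},\qquad-1\le\varphi\le1 .
\end{align}
Write $e=(m_e+y_e)\eta$ with an integer $m_e\ge0$ and $|y_e|\le1/2$, and set
\begin{align}
\bu^\circ(\theta)=\sum_{e\in\cE}\bv_e(z)\omega^e\sum_{j=-k}^kL_j(y_e)\exp\big(\ii(m_e+k+j)\eta\theta\big).
\end{align}
Its frequencies are nonnegative multiples of $\eta$ within $(2k+1)\eta\le\Delta$ of $\cE$, so they belong to $\cF$. Also $\bu^\circ(0)=\bv(0)$ and $\|\bu^\circ\|_1\le(2k+1)2^{2\ell}$. By \eqref{eq:lagrange}, $\bu^\circ$ is within $2^{2\ell}4^{-k}$ of $\exp(\ii k\eta\theta)\bv(\theta)$ on $[-1/\eta,1/\eta]$.

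Divide $\bu^\circ$ by the larger entry of $\bv(0)$, whose modulus is at least $2^{-\ell^5-1}$ by Condition~\ref{c:runs} with $J=\cE$. In view of \eqref{eq:data}, the result meets \eqref{eq:lp} with the bounds $B/2$ and $2^{-k-2}$. So step (ii) succeeds with $\mu\le E+(2k+1)\eta$. Since $\cF\subset\cE+[-3\Delta,3\Delta]$ and $(10k+1)\eta\le1/\rho\le\Delta$, we obtain \eqref{eq:support}. Clearly $\|W\bu\|_1\le B$.

By \eqref{eq:plucker}, \eqref{eq:data} and \eqref{eq:lp}, $|\bu\wedge\bv|\le2^{-k+O(\ell)}$ at each $\theta_t$. Condition~\ref{c:norming} extends a bound of this form to $[-1/\eta,1/\eta]$. On the rest of $[-\pi,\pi]$ we have $|W|\le2^{-k}$ and $|\bu\wedge\bv|\le2^{2\ell}B$. So $W\bu\wedge\bv$, and with it each of its $2^{O(\ell)}$ coefficients, is bounded by $2^{-k+O(\ell^5)}$.
\end{proof}

\subsection{The Multiplier Varies Slowly}
If $\bu\wedge\bv$ were exactly zero, coprimality would give $\bu=g\bv$ for a polynomial $g$, and \eqref{eq:support} would force $\deg g\le1/\rho$. A direct perturbation of this argument, through the Sylvester matrix, loses a factor exponential in $E$. The next theorem gives a local version that loses only $2^{\mathrm{poly}(\ell)}$.

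\begin{theorem}[Slow Variation of the Multiplier]\label{thm:rigid}
Assume Conditions~\ref{c:means} and \ref{c:coprime}. Let $\bu\in\CC[x]^2$ have its exponents in the set \eqref{eq:support}, and suppose that $\|\bu\|_1\le B$ and $\|\bu\wedge\bv\|_1\le\varepsilon:=2^{-k/2}$. Then there is a function $g$, holomorphic for $|\theta|<2\rho$, such that
\begin{align}
|g(\theta)|&\le2^{3\ell^5}&&\text{for complex }\theta\text{ with }|\theta|\le\rho/2,\label{eq:gbound}\\
\|\bu(\theta)-g(\theta)\bv(\theta)\|&\le2^{-k/4}&&\text{for real }\theta\text{ with }|\theta|\le\rho/2.\label{eq:gapprox}
\end{align}
\end{theorem}
\begin{proof}
\emph{Step 1: proportionality up to the factor $\delta$.} Assign each exponent of $\bu$ to a nearest element of $\cE$. This gives $\bu=\cA\mbf y$, where the entries of $\mbf y$ are Laurent polynomials with exponents in $[-4\Delta,4\Delta]$. The summands in \eqref{eq:rows} then have disjoint sets of exponents, so $\|\mbf M\mbf y\|_1\le\varepsilon$.

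By \eqref{eq:ginv}, each column $\mbf p_j$ of $\delta\,\mathrm{Id}-\mbf N\mbf M$ satisfies $\mbf M\mbf p_j=0$ identically in $Z$ and $x$. Hence $(\cA\mbf p_j)\wedge\bv=0$ by \eqref{eq:rows}, and coprimality gives $\cA\mbf p_j=\gamma_j\bv$ with $\gamma_j\in\QQ(Z)[x]$. The left side has degree at most $E+16\ell^3\Delta$, so $\deg\gamma_j\le16\ell^3\Delta$. The coefficients of $\gamma_j$ lie in $\QQ[Z^{\pm1}]$, because one entry of $\bv$ has a unit of that ring as its constant term. We may therefore set $Z=z$. Applying $\cA$ to $\delta\mbf y=\sum_jy_j\mbf p_j+\mbf N\mbf M\mbf y$, where the $y_j$ are the scalar entries of $\mbf y$, we get
\begin{align}\label{eq:step1}
\|\delta\bu-G\bv\|_1\le2^{O(\ell^2)}\varepsilon,\qquad G=\sum_jy_j\gamma_j .
\end{align}
The exponents of $G$ lie in $[-4\Delta,16\ell^3\Delta+4\Delta]$.

\emph{Step 2: separation of the clusters.} Let $\tu$ be the vector obtained by stacking the pairs $\sum_{e\in C}x^{e-\min C}\mbf y_e$, in the same order as for $\tv$. The contribution of a cluster $C$ to $\delta\bu-G\bv$ has its exponents in $[\min C-4\Delta,\ \max C+16\ell^3\Delta+4\Delta]$, and these intervals are disjoint. So $\mbf q=\delta\tu-G\tv$ obeys the bound in \eqref{eq:step1}. Its exponents have modulus at most $d$. For any indices $j,j'$,
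\begin{align}
\delta\,(\tilde u_j\tilde v_{j'}-\tilde u_{j'}\tilde v_j)=q_j\tilde v_{j'}-q_{j'}\tilde v_j ,
\end{align}
and the right side has modulus at most $2^{O(\ell^{13})}\varepsilon$ for $|\theta|\le4\rho$. The function $\log|\tilde u_j\tilde v_{j'}-\tilde u_{j'}\tilde v_j|$ is subharmonic, and the normalized Poisson kernel of a disk is at most $3$ within half its radius. Condition~\ref{c:means} therefore gives
\begin{align}\label{eq:minors}
|\tilde u_j\tilde v_{j'}-\tilde u_{j'}\tilde v_j|\le2^{O(\ell^{15})}\varepsilon\qquad\text{for }|\theta|\le2\rho .
\end{align}

\emph{Step 3: a holomorphic multiplier.} By Condition~\ref{c:coprime}, $g_0=\langle\tu,\tv\rangle/\|\tv\|^2$ is smooth near the disk $|\theta|\le2\rho$. Lagrange's identity and differentiation give
\begin{align}
\|\tu-g_0\tv\|^2=\frac{\sum_{j<j'}|\tilde u_j\tilde v_{j'}-\tilde u_{j'}\tilde v_j|^2}{\|\tv\|^2},\qquad
\frac{\partial g_0}{\partial\bar\theta}=\frac{\langle\tu-g_0\tv,\ \partial\tv/\partial\theta\rangle}{\|\tv\|^2}.
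\end{align}
On this disk $\tv$ and $\partial\tv/\partial\theta$ are bounded by $2^{O(\ell^{13})}$. By \eqref{eq:minors} and Condition~\ref{c:coprime}, both $\|\tu-g_0\tv\|$ and $|\partial g_0/\partial\bar\theta|$ are at most $2^{O(\ell^{17})}\varepsilon$ there. Let $g$ be the Cauchy integral of $g_0$ over the circle $|\theta|=2\rho$. It is holomorphic inside, and the Cauchy--Pompeiu formula gives $|g-g_0|\le4\rho\sup|\partial g_0/\partial\bar\theta|$. Since $k=\ell^{18}$,
\begin{align}\label{eq:stacked}
\|\tu-g\tv\|\le2^{O(\ell^{17})}\varepsilon\le2^{-k/3}\qquad\text{for }|\theta|\le\rho .
\end{align}
For real $\theta$ we have $|x|=1$. Multiplying the pair belonging to $C$ by $x^{\min C}$ and summing over $C$ proves \eqref{eq:gapprox}.

\emph{Step 4: the bound on $g$.} Dividing \eqref{eq:stacked} by $\|\tv\|$ would give only $|g|\le2^{O(\ell^{17})}$. To do better we use the two ends of \eqref{eq:support}. Let $|\theta|=\rho$.

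If $\mathrm{Im}\,\theta\ge0$, then $|x|\le1$. The entries of $\tu$ for the lowest cluster are sums of terms of $\bu$, which has no negative exponents. Hence \eqref{eq:stacked} gives $|g\Phi_0|\le B+1$.

If $\mathrm{Im}\,\theta<0$, then $1\le|x|\le\exp(\rho)$. Multiply the entries for the highest cluster $C$ by $x^{\min C-E}$, which has modulus at most $1$. The entries of $\tu$ become sums of terms of $x^{-E}\bu$, whose exponents are at most $1/\rho$. Hence $|g\Phi_\infty|\le3B+1$.

On the whole circle, then, $\log|g|\le\log(3B+1)+\log^+(1/|\Phi|)$. Subharmonicity and Condition~\ref{c:means} give $\log|g|\le\log(3B+1)+3\ell^3\le3\ell^5$ for $|\theta|\le\rho/2$.
\end{proof}

\subsection{Locating the Exponents}
We now show that a multiplier satisfying \eqref{eq:gbound} cannot blur the frequencies of $\bv$ by more than $s$.

\begin{proposition}\label{prop:round}
Under Conditions~\ref{c:runs}--\ref{c:norming}, the round returns a $\Delta/2$-estimate.
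\end{proposition}
\begin{proof}
By Proposition~\ref{prop:lp}, Theorem~\ref{thm:rigid} applies to $W\bu$. Divide the resulting multiplier by $W$ and call the quotient $g$. By \eqref{eq:W}, $g$ is holomorphic for $|\theta|<\rho$, and \eqref{eq:gbound} and \eqref{eq:gapprox} hold for $\bu$ itself with their right sides doubled. Since $\|\bu(0)\|\ge1$, we have $|g(0)|\ge2^{-2\ell-1}$.

Call a multiple of $s$ \emph{clear} if its distance from $\cE$ is at least $s$. We claim that if $\alpha<\beta$ are clear and $\beta-\alpha\le\Delta$, then
\begin{align}\label{eq:claim}
\Big\|\mbf I(\alpha,\beta)-g(0)\sum_{e\in\cE,\ \alpha<e<\beta}\bv_e(z)\omega^e\Big\|\le2^{-\ell^6/2}.
\end{align}
The Fourier transform of the Gaussian turns \eqref{eq:filter} into
\begin{align}
\mbf I(\alpha,\beta)=\frac1{2\pi\ii}\int_{-\infty}^\infty\bu(\theta)\exp\Big(-\frac{\theta^2}{2T^2}\Big)\frac{\exp(-\ii\alpha\theta)-\exp(-\ii\beta\theta)}{\theta}\,d\theta .
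\end{align}
The last fraction has modulus at most $\Delta$, and $\Delta T=8\ell^4$. Put $H=\ell^3T$, so that $3H\le\rho/2$ and $sH=\ell^6$. Restricting the integral to $[-2H,2H]$ and then replacing $\bu$ by $g\bv$ changes it by at most $O(\ell^4)\big(B\exp(-2\ell^6)+2^{-k/4}\big)$. What remains is
\begin{align}
\sum_{e\in\cE}\bv_e(z)\omega^e\big(\Theta(e-\alpha)-\Theta(e-\beta)\big),\qquad
\Theta(y)=\frac1{2\pi\ii}\int g(\theta)\exp\Big(\ii y\theta-\frac{\theta^2}{2T^2}\Big)\frac{d\theta}\theta ,
\end{align}
where the path runs from $-2H$ to $2H$ and passes just below $0$.

For $y\ge s$, move the path to the other three sides of the rectangle of height $H$ above $[-2H,2H]$. This contributes the residue $g(0)$. For $y\le-s$, use the rectangle below, which contributes no residue. The exponential has modulus at most $\exp(-\ell^6+\ell^6/2)$ on the horizontal side and at most $\exp(-3\ell^6/2)$ on the vertical sides. The new path has length $6H$, and $|\theta|\ge H$ on it. So $\Theta(y)$ is within $2^{3\ell^5+1}\exp(-\ell^6/2)$ of $g(0)$ for $y\ge s$, and of $0$ for $y\le-s$. Summing over $e$ proves \eqref{eq:claim}.

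Call $[\alpha,\alpha+s]$, for $\alpha\in s\ZZ$, a \emph{cell}. A cell with two clear endpoints contains no element of $\cE$, so by \eqref{eq:claim} it is not selected in step (iv). Each $e\in\cE$ prevents at most two consecutive multiples of $s$ from being clear, and these touch at most three cells. Thus at most $3\ell$ values $\alpha$ are selected, each within $2s\le\Delta/2$ of $\cE$.

Conversely, let $e\in\cE$, and let $\alpha<e<\beta$ be the nearest clear points on either side. The interval $[\alpha,\beta]$ consists of at most $2\ell+1$ cells, so its length is at most $\Delta/2$, and all these cells are examined in step (iii). The filter output $\mbf I$ is additive over cells. By \eqref{eq:claim} and Condition~\ref{c:runs}, one of them has
\begin{align}
\|\mbf I\|\ge\frac{2^{-\ell^5-2\ell-1}-2^{-\ell^6/2}}{2\ell+1}\ge\frac2B .
\end{align}
Its left endpoint is selected and lies within $\Delta/2$ of $e$.
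\end{proof}

\subsection{Completion of the Proof}\label{ssec:end}
\begin{proposition}\label{prop:final}
If $\Xi$ is an $\ell^{27}/2$-estimate, then the step of Section~\ref{ssec:final} outputs $\pm\bh$ with probability $1-O(\ell^{-2})$.
\end{proposition}
\begin{proof}
We have $\cE\subset\cF'$, and the pair $\bh^*=X^{-a_0}\bh$ has exponent vectors $a(e)$ for $e\in\cE$. Divided by a nonzero entry of its constant term, it satisfies \eqref{eq:lp2} with room to spare. Hence the least feasible $\mu$ is at most $E$.

For $\mu\le E$, consider the linear map $\bu\mapsto\bu\wedge\bh$ on the real pairs allowed in \eqref{eq:lp2}. By \textbf{[A2]}, a nonzero element of its kernel is $\gamma\bh^*$ for some real Laurent polynomial $\gamma$. Give $X^a$ the weight $w\cdot a$. Lowest weights add under multiplication, and so do highest weights. The extreme weights of $\bh^*$ are $0$ and $E$, while the weights of $\gamma\bh^*$ lie in $[0,\mu]$. Therefore $\mu=E$, and every term of $\gamma$ has weight $0$. The weight-zero part of $\gamma\bh^*$ is then $\gamma\bh_{a_0}$. Since $1$ is the only allowed monomial of weight $0$, $\gamma$ is constant. So the kernel is $\{0\}$ for $\mu<E$, and it is spanned by $\bh^*$ for $\mu=E$.

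The matrix of this map has integer entries, operator norm at most $2^{2\ell}$, and rank at most $2\ell^{29}$. The product of the squares of its nonzero singular values is a positive integer, since up to sign it is a coefficient of the characteristic polynomial of the Gram matrix. Each nonzero singular value is therefore at least $2^{-4\ell^{30}}$.

All the products $\bu\wedge\bh$ lie in the span of at most $\ell|\cF'|\le N$ monomials. These are orthonormal on $\TT^n$ and do not depend on the points $\zeta_t$, so Lemma~\ref{lem:embed} applies with $\kappa=N$. Together with \eqref{eq:plucker}, it shows that with probability $1-O(\ell^{-2})$, for every feasible $\bu$, the coefficient vector of $\bu\wedge\bh$ has Euclidean norm at most $2^{-b/2+O(\ell)}$. Every feasible $\bu$ is then within $2^{-b/4}$ of the kernel.

Because one entry of $\mbf c_0$ equals $1$, this excludes $\mu<E$. For $\mu=E$ it shows that the corresponding entry $c$ of $\bh_{a_0}$ is nonzero and that $\bu$ is within $2^{-b/4+O(\ell)}$ of $\bh^*/c$. Distinct fractions with denominators at most $2^\ell$ differ by at least $2^{-2\ell}$, so rounding returns $\bh^*/c$ exactly. By \textbf{[A2]}, the final normalization gives $\pm\bh$.
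\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $\ell$ rounds. By Propositions~\ref{prop:prob} and \ref{prop:round} and induction, all of them succeed with probability $1-O(1/\ell)$. Proposition~\ref{prop:final} then gives the correct output, with total failure probability $O(1/\ell)\le1/10$. The events involved depend on the query points and hold whichever valid answers the black box returns.

The algorithm aborts whenever $|\Xi|>3\ell$. On every run it therefore solves polynomially many linear programs of polynomial size and evaluates \eqref{eq:filter} polynomially many times. It makes at most $(\ell+1)M$ queries of accuracy $b+1$, all chosen in the sampling stage.
\end{proof}

\section{Discussion}\label{sec:disc}
The usual route to sparse rational interpolation goes back to Kaltofen and Trager \cite{kt}. One restricts $f$ to lines, recovers each restriction by dense interpolation, and thereby obtains separate values of $P$ and $Q$. The methods of \cite{ky,cl,vdhl} refine this route, and it remains in use in recent work \cite[Sec.~2.5]{dp}. Its dense step needs a number of evaluations at least of the order of the degree. Our algorithm never forms a dense univariate fraction. It obtains values of $P$ and $Q$ only up to a slowly varying multiplier, and Proposition~\ref{prop:round} shows that this is enough to gain one bit of every exponent.

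The closest earlier results are \cite{gks} and \cite{kn}. The algorithm of \cite{gks} is deterministic and counts exact arithmetic operations, of which it uses exponentially many in the number of terms. The algorithm of \cite{kn} uses evaluations modulo primes. Its cost is conjectured there to be polylogarithmic in the degree, and it is also exponential in the number of terms. Theorem~\ref{thm:main} replaces this exponential dependence by a polynomial one, unconditionally and in bit complexity.

Three limitations should be noted. First, the proof uses complex analysis, and it does not cover a black box that works only modulo primes or only at real points. Second, $K$ counts the terms of the reduced fraction. The algorithms of \cite{gks,kn} also handle fractions such as $(x^D-1)/(x-1)$, which are sparse only before reduction, and we make no claim about these. Third, the polynomial bounds have very high degree. The theorem determines the complexity class of the problem but does not supply a practical method, and we report no numerical experiments.

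\section{Application: Blind Identification of Multipath Channels}\label{sec:app}
In many applications one observes $(P,Q)$ multiplied by an unknown polynomial that need not be sparse. This suffices for recovery.

\begin{corollary}[Recovery in the Presence of an Unknown Common Factor]\label{cor:blind}
Let $\bh$ satisfy \textbf{[A1]} and \textbf{[A2]}, and let $h'\ge1$ be given. Let $\mbf y\in\ZZ[X]^2$ be nonzero, with $\mbf y\wedge\bh=0$ and with $\|\mbf y\|_1$ and all degrees at most $2^{h'}$. If $\mbf y$ can be evaluated on $\TT^n$ to any requested absolute accuracy, then $\pm\bh$ can be found with probability at least $4/5$. The number of evaluations, their accuracy in bits, and the running time are polynomial in $n$, $K$, $h$, $\log D$ and $h'$.
\end{corollary}
\begin{proof}
Each of the $M'\le(\ell+1)M$ ideal query points is uniformly distributed on $\TT^n$. Put $\lambda=10M'h'$. Apply Lemma~\ref{lem:mahler} to a nonzero entry of $\mbf y$. By Markov's inequality and a union bound, $\|\mbf y\|\ge2^{-\lambda}$ at all of these points with probability at least $9/10$.

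Since $\mbf y$ is $2^{O(h'+\ell)}$-Lipschitz, we can obtain its value at each ideal point to within $2^{-\lambda-b-3\ell}$. Scale this approximation by a power of two so that its norm lies in $[1/2,2]$. The scale factor is at most $2^{\lambda+2}$, so the result satisfies \eqref{eq:oracle}. The proof of Theorem~\ref{thm:main} now applies.
\end{proof}

For $n=1$, let $P$ and $Q$ be the transfer functions of two multipath channels with $K$ distinct delays in all, integer gains, and delays of at most $D$ sampling periods. If both are driven by the same unknown nonzero finite integer sequence, with transform $S$, then the output spectra are $\mbf y=(SP,SQ)$. Coprimality of the channels is the classical condition for blind identifiability, and the classical algorithm solves a linear system with about $2D$ unknowns \cite{xltk}. For sparse channels, $O(K^2)$ Fourier measurements are known to determine the solution under suitable coprimality conditions \cite{mle}, and a nonconvex iterative method has been proposed for finding it \cite{mulan}. Corollary~\ref{cor:blind} gives an algorithm with a worst-case guarantee. Given sufficiently accurate spectral samples, its cost is polynomial in $K$, in the word lengths, and in the logarithms of the delay spread and of the length of the source.

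The corollary also has a consequence that involves no black box. Consider a nonsingular linear system whose entries are supersparse integer polynomials. By Cramer's rule, each entry of the solution is a ratio of two determinants. These have $h'$ polynomial in the size of the system, and they can be approximated on the torus in polynomial time. Given bounds $K$, $D$ and $h$ for the reduced form of an entry, that form can therefore be computed in randomized polynomial time, even when both determinants have exponentially many terms.

\section{Conclusion}
We have shown that a rational function with integer coefficients can be interpolated from approximate values on the unit torus in time polynomial in the supersparse size of its reduced form. The algorithm locates the exponents one bit at a time. In each round a linear program recovers the numerator and denominator up to a common multiplier, and choosing a solution of least degree makes this multiplier vary slowly enough for the exponents to be seen through it. The same algorithm identifies coprime sparse multipath channels without knowledge of their input. Whether a polynomial bound holds for modular black boxes, or for fractions that are sparse only before reduction, remains open.

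\end{document}
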